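# Spectral gap and Ginibre edge statistics for directed Erdős–Rényi graphs of bounded mean degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the adjacency matrix of the directed Erdős–Rényi graph with mean degree $d$, where $1+c\le d\le N^{o(1)}$. In particular, $d$ may be any constant above the percolation threshold. We prove that all eigenvalues other than the Perron eigenvalue $\lambda_1$ have modulus at most $\sqrt d\,(1+C\sqrt{\log N/N})$. We then prove edge universality: near every non-real point of the circle of radius $\sqrt{\lambda_1}$, the eigenvalues converge to the Ginibre edge process. Sparsity has two effects on the limit. It replaces the dimension $N$ by $N(1-1/d)$, and it moves the edge by an independent Gaussian variable. Edge universality for this model was previously known for $d\ge N^{\epsilon}$.

## 1. Introduction

The eigenvalues near the spectral edge of a dense random matrix follow universal laws. How sparse can the matrix be before this fails? The basic test case is the adjacency matrix of an Erdős–Rényi graph with $N$ vertices and mean degree $d$.

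For undirected graphs, the Tracy–Widom law was proved for $d\gg N^{2/3}$ in [EKYY]. Lee and Schnelli [LS] reached $d\gg N^{1/3}$ by identifying a deterministic shift of the edge. For smaller $d$ the shift is random [HLY, HeK], and the Tracy–Widom law reappears for $d\ge N^\epsilon$ once this shift is subtracted [HY]. These results cannot extend to bounded $d$, because below a constant multiple of $\log N$ the extreme eigenvalues are created by vertices of large degree [ADK]. Edge universality at bounded degree is known for random regular graphs [HMY], where the degrees do not fluctuate.

In a directed graph, a vertex of large degree does not by itself create an eigenvalue. For constant $d>1$, the top eigenvalue is $d+o(1)$ and the others have modulus at most $\sqrt d+o(1)$; see [C, BCN], the related work [BCG], and the recent paper [CZ] on the edge of this model. One may therefore hope for universality at every $d>1$. For dense matrices with independent entries, Ginibre edge statistics were established in [TV] under moment matching, and in [CES] without it. He [He] extended them to directed Erdős–Rényi graphs with $d\ge N^\epsilon$, and located the edge in that regime up to an error $N^{-1/2+o(1)}$.

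Our first result, Theorem 2.2, bounds the second eigenvalue with relative error $O(\sqrt{\log N/N})$, for all $d$ from $1+c$ to $N^{o(1)}$. For dense matrices this is the true order of the correction to the spectral radius [CEX].

Our main result, Theorem 2.3, is edge universality in the same range. For $d<1$, with high probability every eigenvalue is zero or a root of unity, so universality holds right down to the percolation threshold. As in [LS, HLY], the edge has to be recentered. Here the correct center is $\sqrt{\lambda_1}$. For bounded $d$ its fluctuations are of the same order as the eigenvalue spacing.

The proof uses neither a local law for the Hermitized matrix nor a bound on its least singular value. We remove a fraction $N^{-1/2+o(1)}$ of the edges and estimate the resolvent of the remaining graph by counting walks of length about $\sqrt N$. This resolvent is close to a matrix of small rank. A central limit theorem then allows us to replace the removed edges by a Gaussian matrix, for which there is an exact formula.

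Several ingredients have precedents. Sorting long walks by diagrams follows Feldheim and Sodin [FS], and discarding walks through dense subgraphs goes back to Friedman [F] and Bordenave [B]. Bounds on characteristic polynomials through second moments appear in [BCG, C]. Our analysis of the Gaussian perturbation uses the partial Schur decomposition in the manner of Maltsev and Osman [MO]; for edge statistics of deformed ensembles see [LZ, CCEJ]. Adding edges to a sparse graph, as a substitute for a Gaussian flow, is the basis of the Hermitian work [HK].

Section 2 states the results and Section 3 outlines the proofs. Section 4 contains preliminary estimates. Section 5 proves Theorem 2.2 and the resolvent bounds from a counting lemma, which is proved in Section 6. Section 7 proves universality.

*Notational conventions.* Constants $c,C>0$ may change from line to line. They do not depend on $N$ or $d$. An event holds *with high probability* (w.h.p.) if its probability tends to one, and $O_P,o_P$ denote bounds in probability. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_k$ for the Schatten norms, so $\|\cdot\|_2$ is the Hilbert–Schmidt norm. A *Ginibre matrix* has independent standard complex Gaussian entries. Point processes converge in distribution for the vague topology.

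## 2. Definitions and main results

### 2.1. The model

**Assumption 2.1.** Fix $c_0>0$. The $N\times N$ matrix $A$ has independent Bernoulli entries with mean $p=d/N$, where $d\ge 1+c_0$ and $\log d=o(\log N)$.

We view $A$ as the adjacency matrix of a directed graph in which loops are allowed. Its eigenvalues are ordered so that $\lambda_1\ge|\lambda_2|\ge\dots\ge|\lambda_N|$. We set
$$
\mathbf e=N^{-1/2}(1,\dots,1)^T,\qquad X=A/\sqrt d-\sqrt d\,\mathbf e\mathbf e^T,\qquad \Lambda=d\log N=N^{o(1)} .
$$

The *Ginibre edge process* $\Pi$ is the determinantal process on $\mathbb C$ with kernel
$$
\frac1{2\pi}\,e^{-|w|^2/2-|w'|^2/2+w\bar w'}\operatorname{erfc}\Big(\frac{w+\bar w'}{\sqrt2}\Big).
$$
If $G$ is an $n\times n$ Ginibre matrix, the correlation functions of the eigenvalues of $G-\sqrt n$ converge to those of $\Pi$, and these determine the law of $\Pi$; see [BS].

### 2.2. Main results

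**Theorem 2.2 (Spectral gap).** *Under Assumption 2.1 there is $C=C(c_0)$ such that w.h.p.*
$$
|\lambda_2|\le \sqrt d\,\Big(1+C\sqrt{\frac{\log N}{N}}\Big).
$$
*Moreover, $g_N:=\sqrt{(d-1)N}\,(\lambda_1/d-1)$ converges in distribution to a standard Gaussian variable $g$.*

**Theorem 2.3 (Edge universality).** *Let Assumption 2.1 hold and fix $\theta\in\mathbb R\setminus\pi\mathbb Z$. Define*
$$
\Pi_N=\sum_{j=1}^N\delta_{w_j},\qquad w_j=\sqrt{N(1-1/d)}\,\Big(\frac{e^{-i\theta}\lambda_j}{\sqrt{\lambda_1}}-1\Big).
$$
*Then $(g_N,\Pi_N)$ converges in distribution to $(g,\Pi)$, where $g$ and $\Pi$ are independent.*

**Corollary 2.4.** *Under the same assumptions:*

1. *If $d\to d_\infty\in(1,\infty]$ and $\sqrt{\lambda_1}$ is replaced by $\sqrt d$ in the definition of $w_j$, the limit is $\Pi$ translated by the independent real variable $g/(2\sqrt{d_\infty})$.*
2. *$\sqrt N\,(|\lambda_2|/\sqrt{\lambda_1}-1)\to+\infty$ in probability.*

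By part 1, a deterministic center gives Ginibre statistics exactly when $d\to\infty$. By part 2, the exponent $1/2$ in Theorem 2.2 is optimal, and the Ramanujan-type inequality $|\lambda_2|\le\sqrt{\lambda_1}$ fails w.h.p.

**Remark 2.5.** We do not treat the two real points of the circle, where real Ginibre statistics are expected. We also do not obtain the limit law of $|\lambda_2|$, which would require control of all angles at once.

## 3. Strategy and outline of proofs

Throughout the paper we put
$$
K=\exp\big((\log N)^{1/4}\big),\qquad \tau=K/\sqrt N,\qquad \epsilon=10^{-3},\qquad \eta=N^{-3/4+\epsilon}.
$$
Thus $K=N^{o(1)}$ and $\log N=K^{o(1)}$. Deleting a fraction of about $\tau$ of the edges moves the spectral edge inwards by about $K$ eigenvalue spacings. The next result describes the resolvent at this distance from the edge.

**Proposition 3.1.** *Let Assumption 2.1 hold and fix $\theta\notin\pi\mathbb Z$. Put $z_*=\sqrt{1+\tau}\,e^{i\theta}$ and $\mathbb D=\{|z-z_*|\le\tau/8\}$. Then w.h.p. $R(z)=(z-X)^{-1}$ exists on $\mathbb D$, and uniformly in $z,z'\in\mathbb D$:*

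(a) $\frac\tau N\|R(z)\|^2\le K^{-5/4}$;

(b) $\Big|\frac\tau N\operatorname{Tr}R(z)R(z')^*-\dfrac{\tau}{z\bar z'-\lambda_1/d}\Big|\le K^{-5/4}$;

(c) $\big(\frac\tau N\big)^2\|R(z_*)\|_4^4=(1+o(1))\,\dfrac{d}{d-1}\,K^{-2}$;

(d) $\sum_x\big((RR^*)_{xx}^2+(R^*R)_{xx}^2\big)\le N^{2+o(1)}$ *and* $\|R(z)^TR(z')\|_2^2\le N^{11/4+o(1)}$;

(e) $\mathbf e^TR\mathbf e=1/z+o(1)$ *and* $\|R\mathbf e\|^2+\|R^T\mathbf e\|^2\le N^{1/2+o(1)}$;

(f) $\log\det(I+\eta^2RR^*)\le N^{4\epsilon/3+o(1)}$.

Both effects of sparsity are visible here. The random edge appears in (b). The factor $d/(d-1)=\sum_{k\ge0}d^{-k}$ in (c) arises because two long paths may share $k$ edges where they cross.

The second ingredient says that conditions like (a)–(c) force Ginibre statistics after a Gaussian perturbation. Let $M\to\infty$. For each $M$, let $Y$ be a deterministic complex $n\times n$ matrix and let $\sigma>0$, with $\log n+|\log\sigma|\le M^{o(1)}$. Put $R_Y(z)=(z-Y)^{-1}$ and $m(z,z')=\sigma^2\operatorname{Tr}R_Y(z)R_Y(z')^*$. We call $(Y,\sigma)$ *critical* if, for some constants $r,C>0$, the matrix $Y$ has no eigenvalue in $\{|z|\le r\}$ and, for $|z|,|z'|\le r$,
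$$
\begin{aligned}
\sigma^2\|R_Y(z)\|^2&\le CM^{-5/4},\\
|m(z,z')-1+z+\bar z'|&\le C\big(|z|^2+|z'|^2+M^{-5/4}\big),\\
\sigma^4\|R_Y(0)\|_4^4&=(1+o(1))M^{-2}.
\end{aligned}\tag{3.1}
$$

**Proposition 3.2.** *If $(Y,\sigma)$ is critical and $G$ is a Ginibre matrix, then the eigenvalues of $M(Y+\sigma G)$ converge to $\Pi$.*

The two propositions are joined in Section 7.2. Part (f) shows that $R$ is close to a matrix of rank at most $N^{2\epsilon}$. The deleted edges therefore act only through a small matrix of linear statistics. By (d), this small matrix is close to a Ginibre matrix.

## 4. Determinants and small subgraphs

### 4.1. Two identities for determinants

Let $Z$ have independent centered entries of variance $\sigma^2$. Distinct products of distinct entries are orthogonal. Hence, if a polynomial $F$ is affine in each entry, $\mathbb E|F(Z)|^2$ depends only on $\sigma$. In particular, the $k\times k$ minors of $Z$ are orthogonal, with variance $k!\,\sigma^{2k}$. By the Cauchy–Binet formula, for deterministic $T$,
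$$
\mathbb E|\det(I-TZ)|^2=\int_0^\infty e^{-u}\det(I+u\sigma^2TT^*)\,du. \tag{4.1}
$$

We also use a known duality formula [G, LZ]. Let $D=\operatorname{diag}(z_1,\dots,z_k)$ and $a(Y)=D\otimes I-I\otimes Y$. For Ginibre matrices $G$ and $Q$ of sizes $n$ and $k$, and real $s$,
$$
\mathbb E\det\begin{pmatrix}a(Y+\sigma G)&-s\\ s&a(Y+\sigma G)^*\end{pmatrix}
=\mathbb E\det\begin{pmatrix}a(Y)&-(s+\sigma Q)\otimes I\\ (s+\sigma Q^*)\otimes I&a(Y)^*\end{pmatrix}.\tag{4.2}
$$
To check it, write both determinants as integrals over Grassmann vectors $\chi_i,\psi_i$, $i\le k$. Averaging over $G$ on the left and over $Q$ on the right produces the same factor $\exp(-\sigma^2\sum_{i,j}(\bar\chi_i\psi_j)(\bar\psi_j\chi_i))$.

Finally, every positive semidefinite matrix $P$ satisfies
$$
\log\det(I+P)\le \operatorname{Tr}P-\frac{\operatorname{Tr}P^2}{2(1+\|P\|)}.\tag{4.3}
$$

### 4.2. Tame sets of edges

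Let $F$ be a set of directed edges, with adjacency matrix $A_F$. We call $F$ *tame* if the series $W_F=\sum_{\ell\ge0}d^{-\ell/2}A_F^\ell$ converges and $\|W_F\|\le(\log N)^7$. Let $\Omega$ be the event that every vertex meets at most $\Lambda^2$ edges and that every set of at most $N^{3/5}$ edges of the graph is tame.

**Lemma 4.1.** *The event $\Omega$ holds w.h.p.*

The proof combines path degeneracy of sparse graphs [NO] with the argument behind Haagerup's inequality [Ha].

*Proof.* **Balls.** The in- and out-spheres of radius $a$ around a vertex are dominated by generation $Z_a$ of a branching process with $\mathrm{Bin}(N,p)$ offspring. The functions $\psi_a(u)=\log\mathbb Ee^{uZ_a}$ satisfy $\psi_{a+1}\le d(e^{\psi_a}-1)$. By induction, $\psi_a(cd^{-a})\le 2c$ for small $c$. So w.h.p. all in- and out-balls of every radius $a$ have at most $Cd^a\log N$ vertices. This includes the degree bound.

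**Tangles.** Ignore directions and put $h=\lfloor\log N/(20\log 2d)\rfloor$. Then $h\to\infty$ and $d^h\ge N^c$. A *thread* is a maximal path whose inner vertices have degree two. A *tangle* is a nonempty multigraph of minimum degree at least two, with no cycle component, whose threads all have length at most $h$.

Suppose a tangle has $k\ge1$ more edges than vertices. It has $s\le3k$ threads and $v=s-k$ vertices of degree at least three. The expected number of tangles with given $k$ and $s$ is at most
$$
\frac{N^vv^{2s}}{v!\,s!}\Big(\sum_{\ell\le h}N^{\ell-1}(2p)^\ell\Big)^s\le\big(CkN^{3/20-1}\big)^k .
$$
Summing over $s$ and $k\le N^{3/5}$ shows that w.h.p. there is no tangle with at most $N^{3/5}$ edges.

**Peeling.** Assume both conclusions, and let $|F|\le N^{3/5}$. As long as the $2$-core has a component that is not a cycle, it has a thread longer than $h$. Delete a middle edge of that thread, and repeat. This gives $F=F_0\sqcup F_1$, where $F_1$ is the set of deleted edges and each component of $F_0$ has at most one cycle. Let $B$ be the set of endpoints of edges of $F_1$.

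After a deletion, the inner vertices of the thread leave the core. So the edges of $F_1$ are vertex-disjoint and are not loops. Moreover,
$$
\text{a non-backtracking path of positive length in } F_0 \text{ from } B \text{ to } B \text{ has length at least } h/3. \tag{4.4}
$$
Indeed, consider the moment at which the earlier of the two corresponding edges is deleted. The path lies in the core at that moment, so it must run from the deleted edge to an end of its thread.

**The norm.** Give $F_0$ an auxiliary orientation in which every vertex has at most one outgoing edge. Write $A_{F_0}=U+V$, where $U$ contains the loops and the edges whose direction agrees with this orientation. Each row of $U$ and each column of $V$ has at most one nonzero entry, and $VU=0$. Therefore
$$
W_{F_0}=\sum_{a,b\ge0}d^{-(a+b)/2}U^aV^b .
$$
The number $\|U^a\|^2$ is the largest column sum of $U^a$, so it is at most $\min(Cd^a\log N,N)$. The same bound holds for $V$. Hence $\|W_{F_0}\|\le C\log^3N$.

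Let $a_0=\lfloor h/7\rfloor$. By (4.4), the partial map defined by $U^{a_0}$ is injective on $B$. So $\|1_BU^a\|\le\|U^{a-a_0}\|$ for $a\ge a_0$, and similarly for $V^b1_B$. By (4.4) again, only terms with $a+b\ge h/3$ contribute to $1_B(W_{F_0}-I)1_B$. Thus
$$
\|1_B(W_{F_0}-I)1_B\|\le Cd^{-a_0/2}\log^3N=o(1).
$$
The matrix $J=d^{-1/2}A_{F_1}$ satisfies $\|J\|\le1$, $J=1_BJ1_B$ and $J^2=0$. Hence $JW_{F_0}J=J1_B(W_{F_0}-I)1_BJ$. It follows that $W_F=\sum_{k\ge0}W_{F_0}(JW_{F_0})^k$ has norm at most $C\log^6N$. ∎

## 5. Proof of Theorem 2.2 and Proposition 3.1

### 5.1. Truncated walks and diagrams

A *walk* is a sequence $\gamma=(x_0,\dots,x_\ell)$ in $\{1,\dots,N\}$, with $\ell\ge0$. Its edges are the pairs $(x_{i-1},x_i)$, and an edge $(x,y)$ is *present* if $A_{xy}=1$. Put $X_\gamma=\prod_iX_{x_{i-1}x_i}$. We define $\tilde X_\gamma=X_\gamma$ if

* every vertex meets at most $\Lambda^2$ distinct present edges of $\gamma$, and
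* the present edges that $\gamma$ uses at least five times form a tame set.

Otherwise we put $\tilde X_\gamma=0$. Let $\tilde X^\ell$ be the matrix obtained from the walk expansion of $X^\ell$ by replacing $X_\gamma$ with $\tilde X_\gamma$. On $\Omega$ we have $\tilde X^\ell=X^\ell$ for all $\ell\le N^{3/5}$.

A *template* is a fixed directed multigraph without isolated vertices, with vertex set $\mathcal I$ and edges $1,\dots,q$. Consider a map $\mathcal I\to\{1,\dots,N\}$ together with walks $\gamma_1,\dots,\gamma_q$, where $\gamma_j$ goes from the image of the tail of edge $j$ to the image of its head. The walks have lengths $\ell_j\le L$, where $1\le L\le\sqrt{N\log N}$. We write $t=L/\sqrt N$. Our aim is to sum $\mathbb E\prod_j\tilde X_{\gamma_j}$ over all such families.

Suppose an edge is used exactly once in the family, and each of its endpoints meets at most $\Lambda^2$ edges of the family. Then the truncations do not depend on this edge, so the expectation vanishes. We discard these families.

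For the remaining families, split the expectation according to the set of present edges, and keep the cases in which no truncation vanishes. Form a directed multigraph on the visited vertices. It has one *solid* edge for each present edge, and one *dashed* edge for each *step* along an absent edge. Keep the walks and forget the vertex labels. We call the result a *diagram* $\Gamma$. If $\Gamma$ has $v_\Gamma$ vertices and $e_\Gamma$ edges, its total contribution is bounded in absolute value by
$$
\operatorname{wt}(\Gamma)=N^{v_\Gamma}p^{e_\Gamma}d^{-\sum_j\ell_j/2}=N^{\chi}\,d^{\,e_\Gamma-\sum_j\ell_j/2},\qquad \chi=v_\Gamma-e_\Gamma .
$$

The *multiplicity* of an edge of $\Gamma$ is the number of steps along it. By construction,
$$
\text{an edge of multiplicity one has a parallel edge or an endpoint of degree larger than }\Lambda^2. \tag{5.1}
$$

The images of $\mathcal I$ are called *marked*. A *node* is a vertex that is marked, or whose in-degree and out-degree are not both one. The nodes cut $\Gamma$ into directed paths, called *chains*. The multiplicity is constant along a chain. Chains of multiplicity one, two and four are called *single*, *double* and *quadruple*. Let $s_2$ be the number of double chains.

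For a node $x$ of degree $D_x$, define
$$
\alpha_x=1-\tfrac14\#\{\text{half-edges at }x\text{ of multiplicity }2\}-\tfrac12\#\{\text{other half-edges at }x\}.
$$
Then
$$
\alpha:=\sum_x\alpha_x=\chi+s_2/2 .
$$

A node is *ordinary* in the following two cases:

* it is a marked leaf on a double chain, so that $\alpha_x=3/4$;
* it is unmarked and its incoming and outgoing multiplicities are $(2,2;2,2)$, $(2,2;4)$ or $(4;2,2)$, so that $\alpha_x=0$.

At an unmarked node, the incoming and outgoing multiplicities have the same sum, and $D_x\ge3$. Checking $D_x=3$, $D_x=4$ and $D_x\ge5$ gives
$$
\alpha_x\le -D_x/20\qquad\text{for every unmarked node that is not ordinary.}\tag{5.2}
$$
A diagram is *regular* if all its nodes are ordinary. In a regular diagram all edges are solid and the truncations play no role. Its exact contribution is
$$
\operatorname{wt}(\Gamma)\,(1-p)^{\sum_j\ell_j}\prod_{i<v_\Gamma}(1-i/N).\tag{5.3}
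$$

**Lemma 5.1 (Diagram estimate).** *Fix a template. The total weight of the diagrams with given $\alpha$ and $s_2$ is at most*
$$
\Lambda^{C(1+|\alpha|)}\,N^{\min(\alpha,\,\alpha/3)}\Big(\frac{Ct}{\sqrt{1+s_2}}\Big)^{s_2}.
$$
*If only regular diagrams are counted, the first factor can be replaced by $C$.*

The lemma is proved in Section 6. We now collect its consequences. Note that $\alpha\in\frac14\mathbb Z$ and $\alpha\le|\mathcal I|$. Hence the diagrams with $\alpha\le\alpha_0$, where $\alpha_0\ge0$, have total weight at most $\Lambda^CN^{\alpha_0}e^{Ct^2}$.

### 5.2. Power counting

**Leading diagrams.** Suppose each component of the template has at least two vertices. Then $\alpha\le3|\mathcal I|/4$. Equality holds only for regular diagrams with $|\mathcal I|$ distinct leaves, which we call *leading*. The other diagrams have total weight at most
$$
N^{3|\mathcal I|/4-1/4+o(1)}e^{Ct^2}.\tag{5.4}
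$$
Contracting the quadruple chains of a leading diagram leaves a graph with leaves and vertices of degree four, which we call *crossings*. A component with $b$ leaves and $u$ crossings has
$$
s_2=b/2+2u,\qquad u\ge b/2-1.\tag{5.5}
$$

**Free ends.** If $\alpha\ge0$, no vertex has degree larger than $\Lambda^2$. By (5.1), no leaf then lies on a single chain. Suppose a node carries just one template vertex, and that vertex has degree one. Its incoming and outgoing multiplicities differ by one. So it has a half-edge of odd multiplicity and degree at least two, which gives $\alpha_x\le1/4$.

Apply this to the template consisting of two disjoint edges, with walks of positive length. We get $\alpha\le3/2$, with equality only for regular diagrams with two leaves. Hence, for $|c_\ell|\le1$,
$$
\mathbb E\Big|\sum_{\ell=1}^Lc_\ell\,\mathbf e^T\tilde X^\ell\mathbf e\Big|^2\le\big(CtN^{-1/2}+N^{-3/4+o(1)}\big)e^{Ct^2}.\tag{5.6}
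$$
Taking the $c_\ell$ to be random signs gives the same bound for $\sum_{\ell=1}^L\mathbb E|\mathbf e^T\tilde X^\ell\mathbf e|^2$.

For short walks we use $N^\alpha t^{s_2}=N^\chi L^{s_2}$. The integer $\chi$ is at most $3/2$, hence at most $1$, and therefore
$$
\mathbb E|\mathbf e^T\tilde X^\ell\mathbf e|^2\le\Lambda^C/N\qquad(1\le\ell\le\log^2N).\tag{5.7}
$$

### 5.3. Proof of Theorem 2.2

**The second eigenvalue.** Take $L=\lfloor\sqrt{N\log N}\rfloor$ and the template with two parallel edges. Lemma 5.1 gives $\mathbb E\|\tilde X^\ell\|_2^2\le N^C$ for $\ell\le L$. So w.h.p.
$$
\|X^\ell\|\le N^C\quad(\ell\le L),\qquad\text{and hence}\qquad \|X^\ell\|\le N^Ce^{C\ell\sqrt{\log N/N}}\quad(\ell\ge0).\tag{5.8}
$$
Let $\delta=C_1\sqrt{\log N/N}$ with $C_1$ large. For $|z|\ge e^\delta$, the series $R(z)=\sum_\ell z^{-\ell-1}X^\ell$ converges, and its terms with $\ell>L$ sum to $o(1)$.

Put $b=\lceil1/\delta\rceil$ and $t_1=b/\sqrt N$. Split $\{1,\dots,L\}$ into blocks of length $b$. On the $j$-th block we apply the Cauchy–Schwarz inequality and (5.6), with $t\le jt_1$ and $t^2\le 2j/C_1$. For large $C_1$ this yields
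$$
\mathbb E\sum_{\ell=1}^Le^{-\delta\ell}|\mathbf e^T\tilde X^\ell\mathbf e|\le C\sum_{j\ge1}e^{-j}\sqrt j\;t_1\,e^{Cj/C_1}=o(1).
$$
Therefore, w.h.p.,
$$
z\,\mathbf e^TR(z)\mathbf e=1+o(1)\qquad\text{uniformly for }|z|\ge e^\delta.\tag{5.9}
$$
We have $\det(z-A/\sqrt d)=\det(z-X)\,(1-\sqrt d\,\mathbf e^TR(z)\mathbf e)$. By Rouché's theorem, $A/\sqrt d$ has exactly one eigenvalue with $|z|\ge e^\delta$, and it equals $(1+o(1))\sqrt d$. This proves the bound on $\lambda_2$.

**The Perron eigenvalue.** Define
$$
a_k=\sqrt N\,\mathbf e^TX^k\mathbf e,\qquad S(\omega)=N^{-1/2}\sum_{k\ge1}(\omega\sqrt d)^{-k}a_k .
$$
The eigenvalue equation says that $\omega=\lambda_1/d$ solves $\omega=1+S(\omega)$.

Expand a joint moment of $q$ of the $a_k$ over untruncated walks. Every edge must be used at least twice, and $\mathbb E|X_{xy}|^h\le1/N$ for $h\ge2$. A shape with $\chi$ more vertices than edges thus contributes at most $N^{\chi-q/2}$. Now $\chi$ is at most the number of tree components. A walk uses each edge of a tree at most once, so each tree component contains at least two walks. Only pairings of identical paths survive in the limit. Hence $a_1,a_2,\dots$ converge jointly to independent standard Gaussians.

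For $q=2$ and $k\le\sqrt{\log N}$ there are only $N^{o(1)}$ shapes, so $\mathbb Ea_k^2\le2$. For larger $k$ we use (5.7) and (5.8). Together these bounds give
$$
\sqrt d\sum_{k>k_1}d^{-k/4}|a_k|\to0\quad\text{in probability, as }N\to\infty\text{ and then }k_1\to\infty .
$$
It follows that
$$
\sup\big\{|S(\omega)|:|\omega|\ge(1+c_0)^{-1/4}\big\}=O_P\big((dN)^{-1/2}\big),\tag{5.10}
$$
and, by Cauchy's estimate for $S'$, that
$$
g_N=\sqrt{d-1}\sum_{k\ge1}d^{-k/2}a_k+o_P(1).\tag{5.11}
$$
The right side converges to a standard Gaussian. ∎

### 5.4. Proof of Proposition 3.1

Now take $L=\lfloor\tau^{-1}\log^2N\rfloor$, so that $t=K^{-1+o(1)}$. Put $\tilde R(z)=\sum_{\ell<L}z^{-\ell-1}\tilde X^\ell$. By (5.8), w.h.p. $\|R(z)-\tilde R(z)\|\le N^{-10}$ for all $|z|\ge1+\tau/4$. This region contains the disc $\mathbb D'$ with center $z_*$ and radius $\tau/5$.

Each quantity that we bound from above is subharmonic in $z$ and in $z'$. Its supremum over $\mathbb D$ is therefore at most $C$ times its average over $\mathbb D'$. So it suffices to bound expectations at fixed points of $\mathbb D'$ and apply Markov's inequality. We use repeatedly that $\tau/N=KN^{-3/2}$.

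**(a)** The template for $\operatorname{Tr}(\tilde R\tilde R^*)^3$ is connected and has six vertices. By (5.5), its leading diagrams have $s_2\ge7$. Lemma 5.1 and (5.4) give $(\tau/N)^3\,\mathbb E\|\tilde R\|_6^6\le K^{-4+o(1)}$. This implies (a), because $4/3>5/4$.

**(b)** The trace is a sum over pairs of walks with the same endpoints. Let $\mathcal O$ be the part of the truncated sum in which the two walks differ.

A leading diagram for $\mathbb E|\mathcal O|^2$ has four leaves. Suppose it has at most one crossing. Then either one component is a bare chain, or all four leaves are attached to the crossing. In both cases the two walks of some pair coincide, which is excluded. So $s_2\ge6$, and
$$
(\tau/N)^2\,\mathbb E|\mathcal O|^2\le K^{-4+o(1)}.
$$

On $\Omega$, the pairs of equal walks contribute $N\sum_{\ell<L}\omega^{-\ell-1}\mathbf e^T(X\circ X)^\ell\mathbf e$. Here $\omega=z\bar z'$ and $\circ$ is the entrywise product. We have
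$$
X\circ X=(1-2p)X/\sqrt d+(1-p)\,\mathbf e\mathbf e^T .
$$
With $\hat S=S(\omega/(1-2p))$, the rank-one perturbation formula gives
$$
\mathbf e^T(\omega-X\circ X)^{-1}\mathbf e=\frac{1+\hat S}{\omega-(1-p)(1+\hat S)} .
$$
By (5.10), w.h.p. this function is holomorphic and $O(1/\tau)$ for $|\omega|\ge1+\tau/4$. Since $|z\bar z'|\ge1+\tau/2$, Cauchy's estimate shows that the terms with $\ell\ge L$ in its Laurent series are negligible. Finally,
$$
\hat S=S(\lambda_1/d)+O(N^{-1+o(1)})=\lambda_1/d-1+O(N^{-1+o(1)}).
$$
So the last fraction equals $(1+O(N^{-1/2+o(1)}))/(\omega-\lambda_1/d)$, and (b) follows.

**(c)** The leading diagrams for $\operatorname{Tr}(\tilde R\tilde R^*)^2$ have $s_2\ge4$. Those with $s_2=4$ are *crosses*. In a cross, two double chains of lengths $\ell_1,\ell_2$ merge, run together for $k\ge0$ steps, and split into double chains of lengths $\ell_3,\ell_4$. By (5.3), the crosses contribute
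$$
(1+o(1))\,N\sum_{\ell_1,\dots,\ell_4\ge1}\;\sum_{k\ge0}d^{-k}\,|z_*|^{-2(\ell_1+\dots+\ell_4)-4k-4}=(1+o(1))\frac{N}{\tau^4}\,\frac d{d-1}.
$$
After multiplication by $(\tau/N)^2$ this is the value in (c). All other diagrams contribute at most $K^{-4+o(1)}$.

For the second moment we use two copies of the template. By (5.5), the leading diagrams have $s_2\ge8$, with equality only for two disjoint crosses. The second moment is thus asymptotic to the square of the mean, and Chebyshev's inequality proves (c).

**(d)** The template for $\sum_x(\tilde R\tilde R^*)_{xx}^2$ has three vertices, and four walks start at $x$. If the three vertices have distinct images, then $\alpha_x\le1/2$ and $\alpha\le2$. Otherwise $\alpha\le3/2$. The sum with $\tilde R^*\tilde R$ is treated in the same way.

The template for $\|\tilde R(z)^T\tilde R(z')\|_2^2$ is that of (c). By (5.4), we only need to consider leading diagrams. At one source, both outgoing walks now come from unconjugated factors. If the chain at this leaf has length $\ell$, it carries the coefficient $(zz')^{-\ell}$. Since $\theta\notin\pi\mathbb Z$, we have $|1-zz'|\ge c$.

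Fix the rest of the diagram and sum over $\ell$. The weight does not depend on $\ell$, and the other factors in (5.3) are monotone in $\ell$. Summation by parts bounds the sum by $C$ times the weight of the diagram with $\ell=1$. Each such diagram extends to $L$ diagrams of the same weight, whose walks have length at most $2L$. By Lemma 5.1 the total is at most $CN^3/L\le N^{5/2}$.

**(e)** The first claim is (5.9). The template for $N\|\tilde R\mathbf e\|^2$ has three vertices, two of which have degree one. By the discussion of free ends, $\alpha\le3/2$. The same holds for $\tilde R^T\mathbf e$.

**(f)** By the Cauchy–Binet formula, $\det(\eta^2+(z-X)(z-X)^*)$ is a positive combination of squared moduli of minors of $z-X$. It is therefore subharmonic in $z$, and by Section 4.1 its mean is the same as for Gaussian entries. Apply (4.2) with $k=1$, $Y=0$ and $\sigma^2=(1-p)/N$. For $|z|\ge1$,
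$$
\begin{aligned}
|z|^{-2N}\,\mathbb E\det\big(\eta^2+(z-X)(z-X)^*\big)&\le\mathbb E\big(1+|\eta+\sigma Q|^2\big)^N\\
&\le CN\int_0^\infty e^{N(2y\eta-c\min(y^2,y^4))}\,y\,dy\le N^Ce^{CN\eta^{4/3}} .
\end{aligned}
$$
Since $N\eta^{4/3}=N^{4\epsilon/3}$, it remains to show that $\big|\log|\det(I-X/z)|\big|\le N^{o(1)}$ w.h.p.

Up to a negligible error, this logarithm is the real part of $-\sum_{1\le\ell<L}z^{-\ell}\operatorname{Tr}\tilde X^\ell/\ell$. Split the sum into dyadic blocks $L'/2<\ell\le L'$, and use the template with two loops. Each marked node has degree at least two, so $\alpha\le1$. Each component contains a cycle, so $\chi\le0$ and $s_2\ge2\alpha$. Apply Lemma 5.1 with $L'$ in place of $L$. For $\alpha\ge0$ we have $N^\alpha(L'/\sqrt N)^{2\alpha}\le L'^2$, so the total weight is at most $\Lambda^CL'^2$. Each block therefore has second moment at most $\Lambda^C$, which proves (f). ∎

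## 6. Diagram estimate: Proof of Lemma 5.1

Consider diagrams with $v$ nodes and $s\ge1$ chains; the case $s=0$ is trivial. Let $\mathfrak d$ be the sum of the degrees of the nodes that are not ordinary. Every marked node has $\alpha_x\le1-D_x/4$. Together with (5.2), this gives
$$
\mathfrak d\le20(|\mathcal I|-\alpha),\qquad s\le4s_2+\mathfrak d,\qquad \chi=v-s .\tag{6.1}
$$

Number the chains. We specify a diagram in the following order:

1. the *skeleton*, that is, the partition of the $2s$ chain ends into nodes, together with the positions of the marks;
2. for each chain and each walk, the number of traversals if it is at most four, and otherwise only the fact that it is at least five;
3. the lengths of the chains, and which edges of the single chains are dashed;
4. the walks.

Item 2 allows at most $C^s$ choices. We sum over the other items in reverse order.

**Step 1: the walks.** For each $j$, call the first four traversals of each chain by $\gamma_j$ its *segments*. Add one fictitious segment from the end of $\gamma_j$ to its start. Let $F_j$ be the union of the chains that $\gamma_j$ uses at least five times. The segments and $F_j$ are determined by items 1–3, and $F_j$ is tame.

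The walk $\gamma_j$ is determined by the cyclic order of its segments and by the walks in $F_j$, possibly of length zero, that join consecutive segments. Give each step of these joining walks its factor $d^{-1/2}$. Their total weight is then at most the permanent of the matrix
$$
\mathcal M_{ab}=W_{F_j}(\text{end of segment }a,\ \text{start of segment }b).
$$

Let $a_x$ and $b_x$ be the numbers of segments that end and start at $x$. Divide each row of $\mathcal M$ by the corresponding $\sqrt{a_x}$, and each column by the corresponding $\sqrt{b_x}$. The resulting matrix has two blocks. One belongs to the nodes of $F_j$ and has norm at most $\|W_{F_j}\|$. The other has norm at most one.

For a $k\times k$ matrix $T$ we have $|\operatorname{per}T|\le\|T\|^k$, since $\operatorname{per}T=\langle u,T^{\otimes k}u\rangle$ for a unit symmetric tensor $u$. The nodes of $F_j$ are not ordinary, so the first block has at most $5\mathfrak d$ rows. Consequently
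$$
\operatorname{per}\mathcal M\le(\log N)^{35\mathfrak d}\prod_x(a_x+b_x)^{(a_x+b_x)/2}.
$$

At an ordinary or isolated node the factor in the product is bounded. At any other node, let $\delta_{x,j}$ be the number of dashed half-edges used by $\gamma_j$. Then $\sum_j\delta_{x,j}\le D_x$. The degree truncation gives
$$
a_x+b_x\le\min\big(4D_x,\ 8\Lambda^2+\delta_{x,j}\big)+2 .
$$
So the factor is at most $\Lambda^{CD_x}\delta_{x,j}!$. Taking the product over $j$, the joining walks contribute at most
$$
C^s\Lambda^{C\mathfrak d}\prod_xD_x!\,.\tag{6.2}
$$

**Step 2: the chains.** Apart from $N^\chi$, the remaining weight is a factor $d^{1-k/2}$ for each edge of a chain that carries $k$ segments.

* A chain of multiplicity at least three has $k\ge3$. The sum over its length is at most $\sum_{\ell\ge1}d^{-\ell/2}\le C$.
* A single chain has length at most two by (5.1), and contributes at most $Cd$. There are at most $\mathfrak d$ single chains.
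* A double chain has weight one. The lengths of the double chains sum to at most $qL$, so they can be chosen in at most $(qL)^{s_2}/s_2!\le C^s(L/s)^{s_2}$ ways.

**Step 3: the skeleton.** Weight each partition of the $2s$ chain ends into $v'$ nonempty blocks by $\prod_xD_x!$. The total is the number of partitions into ordered lists, which is at most $4^s(2s)!/v'!$. Only marked nodes can be isolated, so $v'\ge v-|\mathcal I|$. The marks can be placed in at most $C^s$ ways.

A diagram has no nontrivial automorphism, because its walks cover it. Each diagram is therefore counted $s!$ times. The skeletons and the factorials in (6.2) thus contribute at most
$$
C^s\,s!/v'!\le C^ss^{s-v}.
$$

**Conclusion.** Since $v-s=\alpha-s_2/2$, the product of these bounds is
$$
C^s\Lambda^{C\mathfrak d}\Big(\frac Ns\Big)^{v-s}\Big(\frac Ls\Big)^{s_2}
=C^s\Lambda^{C\mathfrak d}\Big(\frac Ns\Big)^{\alpha}\Big(\frac t{\sqrt s}\Big)^{s_2}.
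$$
We have $s\ge\max(s_2,1)$ and $N^{1/3}\le N/s\le N$. Summing over $s$, $v$ and $\mathfrak d$ subject to (6.1) proves the lemma. For regular diagrams $\mathfrak d=0$, so no power of $\Lambda$ appears. ∎

## 7. Ginibre limit: Proof of Theorem 2.3

### 7.1. Proof of Proposition 3.2

Write $R=R_Y$. We consider points $z_j=w_j/M$, with the $w_j$ in a fixed compact set. By (3.1) and Cauchy's estimate, $\sigma\|R(z)-R(0)\|_2\le C|z|$ for $|z|\le r/2$. Hence
$$
m(z_i,z_j)=1-\frac{w_i+\bar w_j}{M}+o(M^{-1}),\qquad \sigma\|R(z_j)-R(0)\|_4=o(M^{-1/2}).\tag{7.1}
$$

**Step 1: moments of determinants.** We claim that, locally uniformly in $w_1,\dots,w_k$,
$$
\mathbb E\prod_{j=1}^k|\det(I-\sigma R(z_j)G)|^2=M^{k^2}\big(\psi_k(w)+o(1)\big),\tag{7.2}
$$
where
$$
\psi_k(w)=\pi^{-k^2}\int_{\mathbb C^{k\times k}}\exp\Big(-\sum_{i,j}(w_i+\bar w_j)|Q_{ij}|^2-\tfrac12\operatorname{Tr}(Q^*Q)^2\Big)\,dQ .
$$

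Put $\mathbf R=\sigma\bigoplus_jR(z_j)$, and write $Q$ also for $Q\otimes I$. By (4.2) with $s=0$, the left side of (7.2) equals $\mathbb E\det(I+\mathbf R^*Q^*\mathbf RQ)$. Substitute $Q=\sqrt M\,Q'$. For fixed $Q'$, the matrix $T=\mathbf R^*Q^*\mathbf RQ$ satisfies $\|T\|=O(M^{-1/4})$ and $\|T\|_2=O(1)$. Also, by (3.1) and (7.1),
$$
\operatorname{Tr}T=\sum_{i,j}|Q_{ij}|^2m(z_i,z_j),\qquad \operatorname{Tr}T^2=\operatorname{Tr}(Q'^*Q')^2+o(1).
$$
Expanding $\log\det(I+T)$ to second order gives pointwise convergence to the integrand of $\psi_k$.

For domination, use $|\det(I+UV)|^2\le\det(I+UU^*)\det(I+V^*V)$ with $U=\mathbf R^*Q^*$ and $V=\mathbf RQ$. Let $y=\sum_{i,j}|Q'_{ij}|^2$. By (4.3), the integrand, including the Gaussian density, is at most
$$
\exp\Big(Cy-\frac{cy^2}{1+CyM^{-1/4}}\Big)\le Ce^{-y}.
$$
This proves (7.2).

**Step 2: the Schur decomposition.** For a unit vector $u$, let $Y^u$ be the compression of $Y$ to $u^\perp$. Let $\xi=\sigma R(z)\mathbf g$, where $\mathbf g$ is a standard complex Gaussian vector. Let $\nu_{Y,z}(du)$ be the joint density of $\|\xi\|^2$ and the direction of $\xi$, evaluated at $\|\xi\|^2=1$. In polar coordinates,
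$$
\nu_{Y,z}(du)=\pi(\pi\sigma^2)^{-n}\,|\det(z-Y)|^2\,e^{-\|(z-Y)u\|^2/\sigma^2}\,du ,
$$
where $du$ is the volume on projective space with total mass $\pi^{n-1}/(n-1)!$.

Parametrize $B=Y+\sigma G$ by an eigenvalue $z$, its eigenvector $u$, the compression $B^u$, and the remaining row. The Jacobian is $|\det(z-B^u)|^2$. Integrating out the row gives
$$
\mathbb E\sum_{(z,u)}F(z,u,B^u)=\frac1\pi\int d^2z\int\frac{\nu_{Y,z}(du)}{|\det(z-Y)|^2}\;\mathbb E\Big[|\det(z-B')|^2F(z,u,B')\Big],
$$
where $B'=Y^u+\sigma G'$ and $G'$ is a Ginibre matrix of size $n-1$.

We iterate this identity with $Y_0=Y$ and $Y_j=Y_{j-1}^{u_j}$. An ordered $k$-tuple of distinct eigenvalues, together with its Schur vectors $u_1,\dots,u_k$, then has intensity
$$
\pi^{-k}\prod_{i<j}|z_i-z_j|^2\;\prod_{j=1}^k\frac{\nu_{Y_{j-1},z_j}(du_j)\,d^2z_j}{|\det(z_j-Y_{j-1})|^2}\;\;\mathbb E\prod_{j=1}^k|\det(z_j-Y_k-\sigma G_k)|^2 ,\tag{7.3}
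$$
where $G_k$ is a Ginibre matrix of size $n-k$.

**Step 3: the mass of $\nu$.** The variable $\|\xi\|^2$ is a sum of independent exponential variables. Their means are the eigenvalues of $\sigma^2R(z_1)R(z_1)^*$, and are at most $CM^{-5/4}$. By (7.1), the sum has mean $1-2\operatorname{Re}w_1/M+o(1/M)$ and variance $(1+o(1))M^{-2}$.

After centering and multiplication by $M$, its characteristic function tends to $e^{-y^2/2}$ and is bounded by $(1+cy^2)^{-1}$. Fourier inversion shows that the total mass of $\nu_{Y,z_1}$ is
$$
(1+o(1))\,\frac{M}{\sqrt{2\pi}}\,e^{-2(\operatorname{Re}w_1)^2}.\tag{7.4}
$$

**Step 4: compression preserves criticality.** Call a unit vector $u$ *good for $Y$* if
$$
|u^*R(0)u-1|\le M^{-1/5}\qquad\text{and}\qquad \sup_{|z|\le r/4}\|R(z)u\|\le C_2,
$$
where $C_2$ is a large constant.

The matrix $\sigma R(z)R(z_1)$ is a divided difference of $\sigma R$. For $|z|\le r/2$, its Hilbert–Schmidt norm is therefore $O(1)$ and its operator norm is $O(M^{-5/8})$. Also,
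$$
\mathbb E\,\xi^*R(0)\xi=\frac{m(0,z_1)-m(z_1,z_1)}{z_1}=1+O(M^{-5/8}).
$$
The last estimate follows from (3.1) and Cauchy's estimate on a circle of radius $M^{-5/8}$.

Consider the two quadratic forms $\xi^*R(0)\xi$ and $\oint_{|z|=r/2}\|R(z)\xi\|^2\,|dz|$ in the variable $\mathbf g$. Their matrices have Hilbert–Schmidt norm $O(M^{-5/8})$. By the Hanson–Wright inequality [RV], each is within $M^{-1/4}$ of its mean, outside an event of probability $Ce^{-cM^{3/8}}$.

The joint density of $\|\xi\|^2=y$ and the direction $u$ is proportional to $y^{n-1}e^{-y\|(z_1-Y)u\|^2/\sigma^2}$. For $y\in[1-1/n,1]$ it is at least $1/e$ times its value at $y=1$. Since $n\ge cM^{5/4}$ by (3.1), we conclude that
$$
\nu_{Y,z_1}(u\text{ is not good})\le Cn\,e^{-cM^{3/8}}.\tag{7.5}
$$

For good $u$, we have $u^*R(z)u=1+O(M^{-1/5}+|z|)$ near the origin. Furthermore,
$$
\frac{\det(z-Y^u)}{\det(z-Y)}=u^*R(z)u,\qquad R_{Y^u}\oplus0=R-\frac{Ruu^*R}{u^*Ru}.
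$$
So on a smaller fixed disc, the resolvent changes by a rank-one matrix of norm $O(\sigma^{-1}M^{-5/8})$. This changes $m$ by $O(M^{-5/4})$ and $\sigma^4\|R(0)\|_4^4$ by $O(M^{-5/2})$. Hence $(Y^u,\sigma)$ is critical, uniformly over good $u$.

**Step 5: the limit.** First restrict (7.3) to tuples in which each $u_j$ is good for $Y_{j-1}$. Then all the ratios $\det(z_j-Y_k)/\det(z_j-Y_{j-1})$ tend to one. By (7.2), (7.4) and (7.5), the intensity in the variables $w_j$ tends to
$$
\pi^{-k}(2\pi)^{-k/2}\prod_{i<j}|w_i-w_j|^2\prod_je^{-2(\operatorname{Re}w_j)^2}\;\psi_k(w).\tag{7.6}
$$

Next, suppose $u_j$ is the first vector that is not good. There are at most $n^{k-j}$ ways to complete $(z_1,\dots,z_j)$ to a $k$-tuple, so we may use (7.3) with $j$ in place of $k$. The determinant $\det(z-Y_{j-1}-\sigma G_{j-1})$ is affine in $u_j^*G_{j-1}u_j$, with coefficient $-\sigma\det(z-Y_j-\sigma G_j)$. Hölder's inequality and (7.2) therefore give
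$$
\mathbb E\prod_{i\le j}|\det(z_i-Y_j-\sigma G_j)|^2\le\sigma^{-2j}M^C\prod_{i\le j}|\det(z_i-Y_{j-1})|^2 .
$$
By (7.5) and the assumption $\log n+|\log\sigma|\le M^{o(1)}$, the expected number of such tuples tends to zero.

So the correlation functions converge weakly to (7.6), for every critical pair. The pair $Y=-I$, $\sigma=n^{-1/2}$ is critical with $M=\sqrt n$, and in that case $M(Y+\sigma G)=G-\sqrt n$. Hence (7.6) are the correlation functions of $\Pi$. ∎

### 7.2. Proof of Theorem 2.3

**Step 1: splitting the graph.** Put
$$
d_0=\frac d{1+\tau},\qquad p_0=\frac{d_0}N,\qquad p_1=\frac{\tau p_0}{1-p_0}.
$$
Let $A_0$ and $A_1$ be independent Bernoulli matrices with parameters $p_0$ and $p_1$. Their entrywise maximum has the law of $A$, and we take it to be $A$. Since $N^2p_0p_1\to0$, w.h.p. $A=A_0+A_1$. We write
$$
(A_0+A_1)/\sqrt{d_0}=X_0+\mu\,\mathbf e\mathbf e^T+X_1,
$$
where $X_i=(A_i-\mathbb EA_i)/\sqrt{d_0}$ and $\mu\ge\sqrt{d_0}$. The entries of $X_1$ have variance $\sigma^2=(1+O(p))\,\tau/N$.

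The matrix $A_0$ satisfies Assumption 2.1 with $c_0/2$ in place of $c_0$. Let $\lambda_1^0$, $g_N^0$ and $a_k^0$ be the quantities $\lambda_1$, $g_N$ and $a_k$ for $A_0$. Corresponding entries of $X$ and $X_0$ have covariance $(1+o(1))/N$. The moment computation of Section 5.3 then gives $\mathbb E(a_k-a_k^0)^2\to0$ for each fixed $k$. By (5.11), $g_N-g_N^0\to0$ in probability. With $\rho=(\lambda_1^0/d_0+\tau)^{1/2}$, we obtain
$$
\sqrt{\lambda_1/d_0}=\rho+o_P(N^{-1/2}),\qquad \rho=\sqrt{1+\tau}+O_P(N^{-1/2}).\tag{7.7}
$$

From now on we condition on $A_0$ and write $R(z)=(z-X_0)^{-1}$. We assume that the conclusions of Proposition 3.1 hold for $A_0$, and that $|\rho-\sqrt{1+\tau}|\le K^{1/4}N^{-1/2}$. These conditions hold w.h.p. Introduce the coordinates
$$
z=e^{i\theta}\rho\,(1+\tau\zeta),\qquad w=M\zeta,\qquad M=K\sqrt{1-1/d_0}.
$$
Thus $w=\sqrt{N(1-1/d_0)}\,(e^{-i\theta}z/\rho-1)$.

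It suffices to show that, conditionally on any such $A_0$, the eigenvalues of $(A_0+A_1)/\sqrt{d_0}$ converge to $\Pi$ in the coordinate $w$. Indeed, the limit is then independent of $g_N^0$, and (7.7) allows us to replace $\rho$ by $\sqrt{\lambda_1/d_0}$.

**Step 2: the Gaussian model.** Take $Y=(e^{-i\theta}X_0/\rho-1)/\tau$, with noise strength $\sigma/(\rho\tau)$. The disc $|\zeta|\le1/10$ corresponds to a subset of $\mathbb D$.

Part (a) of Proposition 3.1 gives the first condition in (3.1). Part (b) gives
$$
m(\zeta,\zeta')=(1+\zeta+\bar\zeta')^{-1}+O(M^{-5/4}),
$$
which implies the second. The point $z_*$ corresponds to $\zeta=O(K^{-3/4})$. Moving to $\zeta=0$ changes $\sigma R$ by $o(M^{-1/2})$ in Hilbert–Schmidt norm, so part (c) gives the third condition.

By Proposition 3.2, the zeros of
$$
f_G(w)=\det(I-\sigma R(z)G)
$$
converge to $\Pi$.

For the graph, let $R^\mu(z)=(z-X_0-\mu\mathbf e\mathbf e^T)^{-1}$. By Proposition 3.1(e), this matrix exists on $\mathbb D$, and
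$$
\sigma\|R^\mu-R\|_2=\frac{\sigma\mu\,\|R\mathbf e\|\,\|R^T\mathbf e\|}{|1-\mu\,\mathbf e^TR\mathbf e|}\le N^{-1/4+o(1)}.\tag{7.8}
$$
The eigenvalues we want are the zeros of
$$
f(w)=\det(I-R^\mu(z)X_1).
$$

Fix $W>0$ and let $|w|\le5W$. Let $Z$ be either $X_1$ or $\sigma G$, and suppose $\sigma\|T-R(z)\|_2\le M^{-2}$. By (4.1), (4.3) and (3.1),
$$
\mathbb E|\det(I-TZ)|^2\le\int_0^\infty\exp\Big(\frac{Cu}M-\frac{cu^2M^{-2}}{1+CuM^{-5/4}}\Big)\,du\le CM.\tag{7.9}
$$
The map $T\mapsto\det(I-TZ)$ is holomorphic with values in $L^2(\mathbb P)$. For $\sigma\|T-R(z)\|_2\le M^{-2}/2$, Cauchy's estimate gives
$$
\|\det(I-TZ)-\det(I-R(z)Z)\|_{L^2(\mathbb P)}\le CM^3\,\sigma\|T-R(z)\|_2.\tag{7.10}
$$

**Step 3: reduction of the rank.** Let $R_1,\dots,R_j$ be the values of $R$ at $j=\lceil2\log N\rceil$ equally spaced points of the circle $|\zeta|=1/20$. Apply the trapezoidal rule to Cauchy's formula. It shows that, for $|w|\le5W$, the matrix $\sigma R(z)$ is a linear combination of the $\sigma R_i$, up to an error $O(1/N)$ in Hilbert–Schmidt norm. The absolute values of the coefficients sum to at most $2$.

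Put $H=\sum_iR_iR_i^*$ and $H'=\sum_iR_i^*R_i$. Let $P=UU^*$ and $P'=VV^*$ be their spectral projections for $[\eta^{-2},\infty)$, where $U$ and $V$ have orthonormal columns. The function $T\mapsto\log\det(I+T)$ is subadditive on positive semidefinite matrices. So Proposition 3.1(f) gives
$$
\operatorname{rank}P+\eta^2\operatorname{Tr}(I-P)H\le2\log\det(I+\eta^2H)\le N^{4\epsilon/3+o(1)},
$$
and the same bound holds for $P'$ and $H'$. Both ranks are therefore at most $N^{2\epsilon}$, and
$$
\sigma^2\|R(z)-PR(z)P'\|_2^2\le N^{-2\epsilon/3+o(1)}.\tag{7.11}
$$

Define
$$
\hat R(w)=\sigma U^*R(z)V,\qquad \Xi=\sigma^{-1}V^*X_1U,\qquad \hat G=V^*GU .
$$
Then $\hat G$ is a rectangular Ginibre matrix. By (7.8), (7.10) and (7.11), for $|w|\le5W$,
$$
\|f(w)-\det(I-\hat R(w)\Xi)\|_{L^2(\mathbb P)}+\|f_G(w)-\det(I-\hat R(w)\hat G)\|_{L^2(\mathbb P)}\le N^{-c}.\tag{7.12}
$$

**Step 4: coupling $\Xi$ with $\hat G$.** The matrix $\Xi$ is a sum over $x,y$ of independent centered terms. The Hilbert–Schmidt norm of each term is $\sigma^{-1}|(X_1)_{xy}|\,(P'_{xx}P_{yy})^{1/2}$.

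Since $P\le\eta^2H$, Proposition 3.1(d) gives $\sum_yP_{yy}^2\le N^{-1+4\epsilon+o(1)}$. By Hölder's inequality, $\sum_yP_{yy}^{3/2}\le N^{-1/2+3\epsilon+o(1)}$. The same bound holds for $P'$. Moreover, $\mathbb E|(X_1)_{xy}/\sigma|^3\le N^{3/4}$. The third moments of the terms therefore sum to some $\beta\le N^{-1/4+7\epsilon}$.

The covariance of $\Xi$ is the identity. Its pseudo-covariance, with entries $\mathbb E\,\Xi_{ab}\Xi_{a'b'}$, has norm at most $\|U^TU\|_2$. By Proposition 3.1(d),
$$
\|U^TU\|_2^2=\operatorname{Tr}\bar PP\le\eta^4\sum_{i,i'}\|R_i^TR_{i'}\|_2^2\le N^{-1/4+4\epsilon+o(1)} .
$$

We use Yurinskii's coupling [P, Chapter 10]. Let $\Sigma$ be a sum of independent centered vectors in $\mathbb R^k$ whose third moments sum to $\beta$, and let $y>0$. Then $\Sigma$ can be coupled with a Gaussian vector $\Sigma'$ of the same covariance so that
$$
\mathbb P(|\Sigma-\Sigma'|>3y)\le Cb\,(1+|\log b|/k),\qquad b=\beta k/y^3 .
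$$
We apply this with $k\le2N^{4\epsilon}$ and $y=N^{-1/20}$. Removing the pseudo-covariance changes the Gaussian matrix by at most $N^{-1/8+6\epsilon}$, with probability $1-N^{-c}$. Hence we can couple $X_1$ and $G$ so that
$$
\mathbb P\big(\|\Xi-\hat G\|_2>4N^{-1/20}\big)\le N^{-c}.\tag{7.13}
$$

Fix $w$. Let $\hat R=U_1DV_1^*$ be a singular value decomposition, with $D$ invertible. Then
$$
(I-\hat R\hat G)^{-1}\hat R=U_1\big(D^{-1}-V_1^*\hat GU_1\big)^{-1}V_1^* .
$$
The matrix being inverted on the right is a shifted Ginibre matrix of size at most $N^{2\epsilon}$. The distance from one of its rows to the span of the others is at most $y$ with probability at most $y^2$. The squared Hilbert–Schmidt norm of the inverse is the sum of the inverse squares of these distances. So this norm is at most $N^{3\epsilon}$, with probability at least $1-N^{-2\epsilon}$.

Combining this with (7.13), we find that, with probability $1-N^{-c}$,
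$$
\frac{\det(I-\hat R\,\Xi)}{\det(I-\hat R\hat G)}=\det\Big(I-(I-\hat R\hat G)^{-1}\hat R\,(\Xi-\hat G)\Big)=1+O(N^{-c}).
$$
On the exceptional event we use (7.9) and the Cauchy–Schwarz inequality. With (7.12), this gives $\mathbb E|f(w)-f_G(w)|\le N^{-c}$ for each $|w|\le5W$. By subharmonicity, w.h.p.
$$
\sup_{|w|\le4W}|f(w)-f_G(w)|\le N^{-c}.\tag{7.14}
$$

**Step 5: the zeros.** Put $\vartheta=(\log N)^{1/3}$, so that $\log M=o(\vartheta)$ and $N^{-c}\le e^{-\vartheta^2}$. By (7.9) and subharmonicity, w.h.p. $|f_G|\le e^\vartheta$ on $|w|\le4W$.

The law of $G$ is invariant under multiplication by a phase, so Jensen's formula gives $\mathbb E\log|f_G(0)|\ge0$. The positive part of $\log|f_G(0)|$ has mean $O(\log M)$ by (7.9), and hence so does the negative part. Thus w.h.p. $|f_G(0)|\ge e^{-\vartheta}$. By (7.14), $f$ satisfies both bounds up to a factor of two.

By the Poisson–Jensen formula, $\log|f|$ and $\log|f_G|$ then have norm $O(\vartheta)$ in $L^8(\{|w|\le W\})$. So the subset of this disc on which $|f_G|<e^{-\vartheta^2/2}$ has area $O(\vartheta^{-8})$. Outside that subset, (7.14) gives $f/f_G=1+O(e^{-\vartheta^2/2})$. On it we apply Hölder's inequality. We obtain, w.h.p.,
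$$
\int_{|w|\le W}\big|\log|f/f_G|\big|\,d^2w=O(\vartheta^{-6}).
$$
For every smooth $\varphi$ supported in $|w|\le W$, it follows that
$$
\sum_{f(w)=0}\varphi(w)-\sum_{f_G(w)=0}\varphi(w)=\frac1{2\pi}\int\nabla^2\varphi\;\log|f/f_G|\,d^2w\longrightarrow0
$$
in probability. The zeros of $f_G$ converge to $\Pi$, and $W$ is arbitrary. Hence the zeros of $f$ converge to $\Pi$ as well. ∎

### 7.3. Proof of Corollary 2.4

Part 1 follows from Theorem 2.3 and
$$
\sqrt{N(1-1/d)}\,\big(\sqrt{\lambda_1/d}-1\big)=\frac{g_N}{2\sqrt d}+o_P(1).
$$

For part 2, fix $W>0$. The expected number of points of $\Pi$ in $\{W<\operatorname{Re}w<W+1,\ |\operatorname{Im}w|<y\}$ tends to infinity with $y$. The kernel is Hermitian, so the variance of this number is at most its mean. Hence $\Pi$ almost surely has a point with $\operatorname{Re}w>W$. By Theorem 2.3, w.h.p. $|\lambda_2|/\sqrt{\lambda_1}\ge1+W/\sqrt N$. ∎
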